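\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\pr}{\mathrm{prin}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\T}{\mathsf T}
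\newcommand{\dd}{\mathrm d}
\newcommand{\rmax}{\widetilde{\max}}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HW}{HW}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\supp}{supp}
\let\Im\relax
\DeclareMathOperator{\Im}{Im}

\title{Spikes and mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove homological mirror symmetry for every full rank upper cluster variety
such that it and its mirror are smooth of finite type. Nothing is assumed about
the combinatorics of the exchange matrix. We identify degree zero symplectic
cohomology with the dual upper cluster algebra by comparing action estimates on
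the two sides, and then show that this ring determines the Fukaya category.

When there is a reddening sequence, the equivalence is an equivariant cluster
mirror symmetry in the sense of Hu and Shende. In particular, on every marked
surface without punctures and for every simply connected simple group $G$, the
moduli of decorated $G$-local systems is mirror to the moduli of pinned local
systems for the Langlands dual group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A cluster variety contains many tori, and each gives a chart on the mirror. The
difficulty in homological mirror symmetry is the locus which these charts miss.
One can try to reach that locus by induction on the exchange matrix, but then the
matrix must come apart in a prescribed way. The point of this article is that the
induction can be avoided. The center of the Fukaya category can be read from a
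single torus, and when the center is smooth it determines the category.

Homological mirror symmetry was proved for truncated cluster varieties by Gammage
and Le \cite{GL}. For the full varieties, Hlavinka treated really full rank
acyclic quivers \cite{Hl}, and Hu and Shende treated full rank sink-recurrent
seeds \cite{HS1}. The most general previous result is \cite[Theorem~1.7]{HS2}.
It covers the \emph{sub-peelable} matrices: principal submatrices of those built
from the empty matrix by mutating and adjoining sources or sinks. These include
the Fock--Goncharov matrices for $\mathrm{SL}_n$.

We use the notation of \cite{HS2}. Let $B$ be a skew-symmetrizable $m\times m$
integer matrix, let $C$ be an $f\times m$ integer matrix, and suppose that
$\widetilde B=\binom BC$ has rank $m$. The spectrum of the upper cluster algebra,
with frozen variables inverted, is $\cU(\widetilde B)$. For $C=I_m$ we write
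$\cU_\pr(B)$. The mirror is
\[
 \cX(\widetilde B^\vee)
 =\bigl[\bigl(\cU_\pr(-B^\T)\times(\C^*)^f\bigr)/(\C^*)^m\bigr],
\]
where the torus acts on seed coordinates with weights $[\,I_m\mid B^\T\mid C^\T\,]$.
We write $\Fuk$ for the split-closed derived wrapped Fukaya category over $\C$.
Unless another form is named, it is taken for the affine Weinstein structure and
graded by the logarithmic volume form of a seed torus.

\begin{theorem}\label{thm:main}
Let $\widetilde B$ have full rank. If $\cU(\widetilde B)$ and
$\cX(\widetilde B^\vee)$ are smooth of finite type, then
\[
 \Fuk(\cU(\widetilde B))\simeq\Perf(\cX(\widetilde B^\vee)).
\]
\end{theorem}

The hypothesis on $\cU(\widetilde B)$ is what makes the left side defined. A
mirror of finite type must be smooth for the conclusion to hold, since the left
side is homologically smooth. For skew-symmetric $B$ we have $-B^\T=B$, and the
hypothesis on the mirror follows from the one on $\cU(\widetilde B)$. Thus the
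theorem applies to every smooth full rank cluster variety of finite type defined
by a quiver. By \cite{Muller}, this includes every full rank locally acyclic
quiver.

Hu and Shende prove more than an equivalence. Their \emph{equivariant cluster
mirror symmetry} \cite[Definition~1.4]{HS2} asks for a Liouville form making all
unitary seed tori exact. The equivalence must carry $\cO$ to the positive locus
$L_+$, match each Viterbo restriction to a seed torus with restriction to the
dual chart, and respect twists by local systems from the frozen torus. We obtain
this under the hypothesis which they use to construct the form.

\begin{theorem}\label{thm:cluster}
Suppose in addition that $B$ has a reddening sequence. Then $\widetilde B$
satisfies equivariant cluster mirror symmetry, for a Liouville form whose
symplectic form is symplectomorphic to the affine K\"ahler one.
\end{theorem}

Sub-peelable matrices satisfy these hypotheses
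\cite[Lemma~2.2 and Section~7]{HS2}, so Theorem~\ref{thm:cluster} contains the
mirror theorem of that paper. It also removes the restriction to type $A$ from
\cite[Corollary~1.8]{HS2}, and gives the surface version of
\cite[Conjecture~1.5]{GS15} in all types.

\begin{corollary}\label{cor:FG}
Let $G$ be a simply connected simple group, with Langlands dual $G^\vee$. Let
$\Sigma$ be a compact connected oriented surface with nonempty boundary, no
punctures, a marked point on each boundary component, and at least three marked
points if it is a disk. There is an equivariant cluster mirror symmetry
$\Fuk(\mathcal A^\times_{G,\Sigma})\simeq\Perf(\mathcal P_{G^\vee,\Sigma})$.
\end{corollary}

The main new symplectic result is the following.

\begin{theorem}\label{thm:SH}
Suppose $X=\cU_\pr(B)$ and $X^\vee=\cU_\pr(-B^\T)$ are smooth of finite type.
Then Viterbo restriction to a seed torus is an isomorphism
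$\SH^0(X)\xrightarrow{\sim}\cO(X^\vee)$.
\end{theorem}

Ganatra and Pomerleano \cite{GP,Pom} determine the dimensions of the action
filtration on $\SH^0(X)$. To see where the classes restrict, we enlarge a
Liouville domain by a spike whose tip lies in the seed torus. Shaving the tip
changes the dimensions, so some class is carried by an orbit at the tip, and that
orbit is visible to Viterbo restriction. This produces functions on $X^\vee$ with
prescribed leading term, whose Newton polytopes are bounded in terms of functions
on $X$. The same construction on $X^\vee$ shows that we have found them all. The
bound is a counterpart of theta reciprocity \cite{CMMM}, which we do not use.
Estimating Newton polytopes by embedded cotangent neighborhoods is close to the
flux methods of \cite{STV}. The shaving argument was suggested by the
Mayer--Vietoris property of \cite{Var}.

The closest precedent for passing from $\SH^0$ to the category is Pomerleano's
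criterion \cite{Pom}. It requires an anticanonical normal crossings boundary and
a Lagrangian with endomorphism ring $\SH^0$. We have neither in general.
Theorem~\ref{thm:recognition} replaces them by a separability argument.

\begin{remark}
Without a reddening sequence we do not identify the object mirror to $\cO$ with
$L_+$. We also do not know whether the smoothness hypotheses force a reddening
sequence to exist; Theorem~\ref{thm:main} does not depend on the answer.
\end{remark}

All tensor products and functors are derived.

\section{When Calabi--Yau categories are commutative}

By a \emph{localization} $\Perf(\cE)\to\Perf(\cE')$ we mean extension of scalars
along a map of dg algebras with $\cE'\otimes_\cE\cE'\simeq\cE'$. Such a functor
induces a map on Hochschild cohomology. We write
$\cE^e=\cE\otimes_\C\cE^{\mathrm{op}}$, and $\Delta$ for the diagonal bimodule.

\begin{theorem}\label{thm:recognition}
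Let $\cE$ be a homologically smooth dg algebra with an isomorphism of bimodules
$\RHom_{\cE^e}(\Delta,\cE^e)[n]\simeq\Delta$. Suppose:
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item $A=\HH^0(\cE)$ is a smooth finitely generated domain of dimension $n$ with
trivial canonical bundle, $\HH^{<0}(\cE)=0$, and each $\HH^j(\cE)$ is finite
over $A$.
\item There are affine open sets $O_k\subset\Spec A$ whose union has complement
of codimension at least two, and localizations $q_k:\Perf(\cE)\to\Perf(O_k)$
inducing restriction of functions on $\HH^0$, such that each $q_k(\cE)$ has
nonzero rank.
\end{enumerate}
Then there is an $A$-linear equivalence $\Perf(A)\simeq\Perf(\cE)$.
\end{theorem}

\begin{proof}
By (H1), $A$ is the connective cover of the $E_2$-algebra of Hochschild cochains.
Hence $\cE$ is an $A$-algebra, and the $q_k$ are $A$-linear. Put
$\cR=\cE\otimes_A\cE^{\mathrm{op}}$.

First we show that $\Delta$ is a retract of $\cR$ as an $\cR$-module. Since
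$\RHom_{A^e}(A,A^e)\simeq A[-n]$, adjunction gives isomorphisms of bimodules
\begin{equation}\label{eq:relCY}
 \RHom_\cR(\Delta,\cR)\simeq\RHom_{\cE^e}(\Delta,\cE^e)[n]\simeq\cE.
\end{equation}
Let $d:\Delta\to\cR$ correspond to $1\in\cE$, and let $z:\Delta\to\Delta$ be its
composite with multiplication. After forgetting the $A$-linear structure, $z$ is
an element of $\HH^0(\cE)=A$. It suffices to show that this element is a unit.

Put $P=q_k(\cE)$ and $\cE'=\REnd(P)=P\otimes P^\vee$. The bimodule $\Delta$ is
perfect and base changes to the diagonal of $\cE'$. So \eqref{eq:relCY} base
changes to an isomorphism of the same form for $\cE'$, compatibly with $d$ and
$z$. For $P\otimes P^\vee$ there is also a canonical such isomorphism, for which
$d$ is coevaluation and $z$ is the rank of $P$. Two bimodule isomorphisms differ
by a unit of $\cO(O_k)$. Thus $z$ is invertible on each $O_k$, and so on
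$\Spec A$.

Next we compute $Z=\REnd_\cR(\Delta)$. By the first step it commutes with base
change in $A$, and $Z\to\cE$ is a split injection of $A$-modules. This map
factors through the Hochschild cochains of $\cE$. Therefore $H^j(Z)$ is finite
over $A$, vanishes for $j<0$, and is $A$ for $j=0$. Let $\K$ be a residue field
of $A$. The graded algebra $H=H^*(\cE\otimes_A\K)$ has a separability idempotent
$\sum x_i\otimes y_i$. It is therefore semisimple, and finite dimensional, being
spanned by the $x_iy_j$. Its graded center $H^*(Z\otimes_A\K)$ contains no
homogeneous nilpotents, so lies in degree zero. For $t\in A$ there is an injection
$H^j(Z)/t\hookrightarrow H^j(\operatorname{cone}(t:Z\to Z))$. Apply this
successively to regular parameters at a closed point. Nakayama's lemma gives
$H^j(Z)=0$ for $j>0$. So $Z=A$, and each $H$ is central simple.

It follows that the compact $\cR$-module $\Delta$ is a generator. Indeed, if
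$\RHom_\cR(\Delta,\mathcal M)=0$, then the same holds over each $\K$, where
$H\otimes H^{\mathrm{op}}$ is simple. Thus $\mathcal M\otimes_A\K=0$ for every
$\K$, and $\mathcal M=0$ by \cite{Neeman}. We conclude that $\Mod_\cR\simeq\Mod_A$.
So $\Mod_\cE$ is an invertible $A$-linear category; that is, $\cE$ is a derived
Azumaya algebra \cite{Toen}.

By \cite{Toen}, such algebras are classified up to Morita equivalence by
\[
 H^1_{\text{\'et}}(A,\Z)\times H^2_{\text{\'et}}(A,\mathbb G_m).
\]
As $A$ is regular, the first group vanishes and the second injects into the
Brauer group of the function field. Over that field, $q_k$ is a nonzero
localization of the category of complexes over a division algebra, hence an
equivalence. So the class of $\cE$ is trivial.
\end{proof}

The passage from central separable to Azumaya is classical for ordinary rings,
and is studied in homotopical algebra by Ramzi \cite{Ramzi}.

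\section{Actions on principal cluster varieties}

In this section and the next, $X=\cU_\pr(B)$ and $X^\vee=\cU_\pr(-B^\T)$ are
smooth of finite type. We put $n=2m$, $S=\SH^0(X)$ and $A=\cO(X^\vee)$.

\subsection{Coordinates}\label{sec:coordinates}

Let $T\subset X$ be the initial seed torus, with coordinates $x_i,y_i$, character
lattice $M$ and cocharacter lattice $N$. Write its points as
$z=\exp(u+2\pi\mathrm i\vartheta)$, with $u\in N_\R$ and $\vartheta\in N_\R/N$,
and put $L=\{u=0\}$. Let $e_i\in N$ be the cocharacter which scales only $x_i$.
Let $\hat e_i\in M$ be the exponent of $y_i\prod_jx_j^{B_{ji}}$. The \emph{degree}
$\deg p\in\Z^m$ of $p\in N$ is its pairing with the exponents of $y_1,\dots,y_m$.
Winding numbers of the $y_i$ similarly give a grading $S=\bigoplus S_\nu$.

By \cite[Corollary~1.9]{BFZ}, $\cO(X)\subset\C[M]$ is described as follows:
\begin{equation}\label{eq:upper}
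 \text{for all $k$ and $j>0$, the part of $e_k$-weight $-j$ is divisible by }
 (1+z^{\hat e_k})^j.
\end{equation}
In particular $z^q$ is regular when $q$ lies in the cone
$M_+=\{q\in M_\R:\langle q,e_k\rangle\ge0\text{ for all }k\}$. It vanishes on
$X\setminus T$ when $q$ is interior to this cone.

The dual seed torus is $\Spec\C[N]$. Its cluster coordinates $(a_i,b_i)$ are
determined by $z^{e_i}=b_i\prod_ja_j^{-B_{ij}}$ and by requiring $a_i^{-1}$ to be
the cocharacter scaling only $y_i$ \cite[Section~5.2]{HS2}. The order of $z^p$ in
$a_k$ is $-\langle\hat e_k,p\rangle$. Hence $A\subset\C[N]$ is given by
\eqref{eq:upper} with $(e_k,\hat e_k)$ replaced by $(-\hat e_k,-e_k)$. In the
coordinates $(a_i,b_i^{-1})$ this presents $X^\vee$ as $\cU_\pr(B^\T)$. Making the
replacement twice returns $X$. Thus everything we prove for $X$ also holds for
$X^\vee$, with $M$ and $N$ exchanged.

For a nonzero Laurent polynomial $g$, let $h_g$ be the support function of its
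Newton polytope, so $h_g(p)=\max_{q\in\supp g}\langle q,p\rangle$. Fix a generic
$u_*\in N_\R$ with all $\langle\hat e_k,u_*\rangle<0$. For $g\in\C[M]$, let
$\lead g$ be the exponent maximizing the pairing with $u_*$. The same convention
on $X^\vee$ defines $\lead$ on $\C[N]$ by a generic vector which is positive on
all $e_k$.

Let $U_k\subset X$ be the locus where $x_j\ne0$ for $j\ne k$, and define
$U_k^\vee\subset X^\vee$ similarly. Then $U_k\cong\cN\times(\C^*)^{n-2}$, where
$\cN=\cU_\pr([0])$. We have $\cO(X)=\bigcap_k\cO(U_k)$, so $\bigcup_kU_k$ has
complement of codimension at least two. The same holds on $X^\vee$.

\subsection{Admissible forms}

The cluster two-form $\Omega$ is holomorphic symplectic on $X$
\cite[Lemma~5.3]{HS2}. Its top power is a constant multiple of the logarithmic
volume form $\eta$. On $T$ we have
\[
 \Im\Omega=\dd\lambda_\tor,\qquad
 \lambda_\tor=\langle Ku,\dd\vartheta\rangle,
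\]
where $K:N_\R\to M_\R$ is skew and invertible. Moreover $\langle Ku,e_k\rangle$ is
a positive multiple of $\langle\hat e_k,u\rangle$. In particular $-Ku_*$ is
interior to $M_+$.

We need the following rank one input, from \cite{HS1} and the proof of
\cite[Lemma~6.17]{HS2}. Each $U_k$ has a finite type Weinstein form $\lambda_k$
with $\dd\lambda_k=\Im\Omega$ and $\lambda_k=\lambda_\tor+\dd F_k$ on $T$. There
is an equivalence
\begin{equation}\label{eq:rankone}
 \Fuk(U_k,\lambda_k)\simeq\Perf(U_k^\vee)
\end{equation}
taking Viterbo restriction to $L$ to restriction to $\Spec\C[N]$.

\begin{lemma}\label{lem:primitive}
There is a primitive $\lambda$ of $\Im\Omega$ on $X$ such that
$\lambda-\lambda_\tor$ is exact on $T$.
\end{lemma}
\begin{proof}
The sets $U_k\setminus T$ are closed and disjoint in $X^\circ=\bigcup U_k$. Take
cutoffs $\varrho_k$ equal to one near them, with disjoint supports. Then
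$\lambda_\tor+\dd\sum\varrho_kF_k$ extends smoothly to $X^\circ$. The complement
of $X^\circ$ has real codimension at least four, so
$H^j(X;\R)\cong H^j(X^\circ;\R)$ for $j\le2$. The claim follows.
\end{proof}

Since $H_1(T)\to H_1(U_k)$ is onto, $\lambda-\lambda_k$ is exact on $U_k$. After
adding an exact form, we may assume $\lambda=\lambda_\tor$ on any given compact
subset of $T$. We will do so without further comment.

Let $I$ be the complex structure, and put $\dd^c\phi=-\frac1{2\pi}\dd\phi\circ I$.
For a function of $u$ this is $\langle\nabla\phi,\dd\vartheta\rangle$. Fix a closed
embedding $\iota:X\to\C^r$ and put $\phi_\infty=|\iota|^2$. We write $\rmax$ for a
regularized maximum, equal to the maximum where the arguments differ by at least
one. We abbreviate plurisubharmonic to psh.

\begin{definition}
A one-form $\theta$ on $X$ is \emph{admissible} if it is a positive constant
multiple of $\dd^c\phi_\infty$ outside a compact set, and if at each point
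$\dd\theta$ either tames $I$ or equals $\epsilon\Im\Omega+\gamma$, with
$\epsilon>0$ and $\gamma$ a semipositive $(1,1)$-form.
\end{definition}

\begin{lemma}\label{lem:admissible}
The admissible forms are a convex set of Liouville forms. If $\phi$ is a smooth
psh function of at most logarithmic growth and $\epsilon>0$, then
$\dd^c\phi+\epsilon\lambda$ agrees on any given compact set with an admissible form.
\end{lemma}
\begin{proof}
Convexity follows from $\Im\Omega(v,Iv)=0$. If $v$ is in the kernel of
$\epsilon\Im\Omega+\gamma$, then $\gamma(v,Iv)=0$. So $v$ is in the kernel of
$\gamma$, hence of $\Im\Omega$, and $v=0$. For the last claim take
$\dd^c\,\rmax(\phi,\Lambda(\phi_\infty-R))+\epsilon\varrho\lambda$. Here $R$ is
large, $\varrho$ is cut off in $R+1\le\phi_\infty\le R+2$, and $\Lambda$ is large
enough that the form tames $I$ there.
\end{proof}

Thus all admissible forms have canonically the same symplectic cohomology and
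Fukaya category. They are limits of taming forms, so $\eta$ grades them. The torus
$L$ has Maslov class zero, and this characterizes the grading, as $H^1(X)$ injects
into $H^1(L)$. The same applies on $U_k$, so our grading is the one in
\eqref{eq:rankone}.

The admissible forms for which $L$ is an exact Lagrangian form a nonempty convex
set. Viterbo restriction therefore gives a well defined graded ring homomorphism
\[
 \rho:S\longrightarrow\SH^0(T^*L)=\C[N].
\]
Here $z^p$ is represented by the Reeb orbits of homology class $p$.

We recall the standard facts about $\cW=\Fuk(X)$ that we need. It is generated by
cocores \cite{CDRGG,GPS}. It is smooth and $n$-Calabi--Yau, with
$\SH^*(X)\cong\HH^*(\cW)$ \cite{Ganatra}. Restriction to a Liouville subdomain with
Weinstein completion is a localization \cite{Sylvan,GPS}. It is transitive, and it
preserves compact exact branes in the subdomain along with the morphisms into them.

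\begin{lemma}\label{lem:wall}
There are localizations $q_k:\cW\to\Perf(U_k^\vee)$ which induce $\rho$ on $\HH^0$.
In particular $\rho(S)\subset A$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:admissible}, a Liouville domain for $\lambda_k$ containing $L$
is, after scaling, a subdomain for an admissible form. Restriction and
\eqref{eq:rankone} give $q_k$. An element $s\in S$ acts on $L$, equipped with a
rank one local system $\xi$, by the scalar $\rho(s)(\xi)$. The functor $q_k$ takes
this brane to the skyscraper at $\xi$. So the induced map $S\to\cO(U_k^\vee)$ is
$\rho$. Finally, $A=\bigcap\cO(U_k^\vee)$.
\end{proof}

\subsection{Spectral numbers}

Suppose $V\subset X$ is a Liouville domain for an admissible form $\theta$. For
$s\in S$, let $c(s;V,\theta)$ be the infimum of those $a>0$ for which the
restriction of $s$ to $V$ comes from the Floer cohomology of slope $a$. We use
the following standard properties; see \cite{Viterbo,GH}.
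\begin{enumerate}[label=\textup{(S\arabic*)}]
\item $c$ is homogeneous in $\theta$, and does not increase on passing to an
exactly embedded subdomain.
\item $c$ is zero or a Reeb period. The periods form a closed set of measure zero.
\item Along a Liouville homotopy with boundary contact forms $\alpha_t$ and Reeb
fields $R_t$, the rate of change of $\log c$ is at most $\max|\dot\alpha_t(R_t)|$.
\end{enumerate}
For a smooth strictly convex body $\Pi\subset M_\R$ with $0$ in its interior, let
$W_\Pi=\Pi\times L\subset T^*L$, with the form $\langle\mu,\dd\vartheta\rangle$.
Each nonzero $p\in N$ gives a single torus of Reeb orbits, of period
$h_\Pi(p)=\max_\Pi\langle\,\cdot\,,p\rangle$. Hence the spectral number of
$g\in\C[N]$ on $W_\Pi$ is $\max_\Pi h_g$.

\begin{lemma}\label{lem:touch}
Let $W_\Pi\subset V$ be a subdomain for the same Liouville form. Suppose the two
boundaries agree near the torus $\Theta$ of orbits of class $p$ and period $a$.
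Suppose no other orbit on $\partial V$ has period near $a$. If $c(s;V)=a$, then
$z^p$ occurs in the restriction of $s$ to $W_\Pi$.
\end{lemma}
\begin{proof}
Let $r_V,r_W$ be the Liouville coordinates. Take a convex Hamiltonian $H=h(r_V)$
of slope slightly greater than $a$. Perturb it along $\Theta$ by a perfect Morse
function, and generically elsewhere. Then $\Theta$ contributes exactly one
generator $\gamma$ of degree zero. We normalize actions to increase with the
period, so all other generators of degree zero have smaller action. Since
$c(s;V)=a$, the class $s$ is represented by a cocycle in which $\gamma$ has
nonzero coefficient.

Restriction is computed by monotone continuation to Viterbo's step Hamiltonian
$H'\ge H$, followed by passage to the generators in $W_\Pi$ and its collar. We have
$r_W\ge r_V$, with equality on the cone over a neighborhood of $\Theta$. So we can
take $H'=H$ near the orbits coming from $\Theta$, perturbation included.
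Continuation does not increase action, and a solution which preserves action is
constant. The coefficient of $\gamma$ is therefore unchanged. In $W_\Pi$, the orbit
$\gamma$ is the only generator of class $p$ and degree zero, and it represents a
nonzero multiple of $z^p$.
\end{proof}

A \emph{potential} is a smooth psh function $\phi$ on $X$ which, outside a compact
set, is strictly psh and lies between two positive multiples of $\log\phi_\infty$.
For a large regular value $R$, put
\[
 c(s;\phi,R)=\lim_{\epsilon\to0}c(s;\{\phi\le R\},\dd^c\phi+\epsilon\lambda),
 \qquad c_\phi(s)=\sup_Rc(s;\phi,R).
\]
By convexity and (S3), the limit exists. It is also the limit along any admissible
forms converging smoothly to $\dd^c\phi$ near $\{\phi=R\}$. By (S1) it is
nondecreasing in $R$.

\begin{lemma}\label{lem:monotone}
If $\phi'-\phi$ is bounded above, then $c_{\phi'}\le c_\phi$.
\end{lemma}
\begin{proof}
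Fix $R$ and $\delta>0$. For large $C$, the potential $\rmax(\phi',(1+\delta)\phi-C)$
equals $\phi'$ near $\{\phi'\le R\}$ and equals $(1+\delta)\phi-C$ near infinity.
By (S1), $c(s;\phi',R)\le(1+\delta)c_\phi(s)$.
\end{proof}

\subsection{Counting classes}

Let $\overline X$ be a smooth projective compactification with simple normal
crossings boundary $D$, and let $\sum\kappa_iD_i$ be ample with all $\kappa_i>0$.
A positively curved metric on this line bundle gives a \emph{standard} potential
$\phi=-\log\|\sigma\|$, where $\sigma$ is the canonical section.

The form $\eta$ has at most simple poles along $D$ \cite[Lemma~4.5]{HS2}. Consider
the integral monomial valuations along strata of the components on which $\eta$
has a pole. These are exactly the valuations $g\mapsto-h_g(p)$ with $p\in N$
\cite[Section~1]{GHK}. Let $w(p)$ be the value of such a valuation on
$\sum\kappa_iD_i$.

We use the following results of Ganatra and Pomerleano. The K\"ahler form deforms
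through symplectic forms $\omega_t=\omega_0+\dd\beta_t$ on $\overline X$, for which
$D$ remains a positively intersecting symplectic divisor, to a form which is
standard near $D$. Put $\theta_t=\dd^c\phi+\beta_t$. The action filtrations of
Liouville domains exhausting $(X,\theta_1)$ converge to an exhaustive
multiplicative filtration $F$ on $\SH^*(X)$, compatible with winding numbers
\cite[Section~2, Remark~2.20, and Theorem~1.1]{GP}. In our situation
$\SH^{<0}(X)=0$, and the spectral sequence degenerates in degree zero
\cite[Theorem~4.21 and Corollary~4.22]{Pom}. So $\operatorname{gr}_FS$ is a
Stanley--Reisner ring. It has one basis element for each $p\in N$, of weight $w(p)$
and degree $\deg p$. This ring is reduced with weight zero part $\C$, whence
\begin{equation}\label{eq:idempotent}
 \text{$S$ has no idempotents other than $0$ and $1$.}
\end{equation}
Finally, each $\SH^j(X)$ is finite over $S$ \cite[Lemma~4.4]{HS2}.

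\begin{lemma}\label{lem:standard}
For a standard potential $\phi$, we have $F_aS=\{s:c_\phi(s)\le a\}$.
\end{lemma}
\begin{proof}
Measure norms in a metric on $\overline X$, so that $|\dd\phi|\to\infty$ at $D$.
We use McLean's estimate for positively intersecting symplectic divisors. For
each $t$, one can add an exact form to $\theta_t$ so that its Liouville field $Z_t$
satisfies, near $D$,
\[
 \dd\phi(Z_t)\ge c|\dd\phi|^2,\qquad |Z_t|\le C|\dd\phi|
\]
for constants $c,C>0$. See \cite[Proposition~5.8]{McL16} and, for the quantitative
form, \cite[Section~5]{McL19}. These treat positive wrapping numbers. Only the polar
part of the primitive enters, so negative wrapping numbers reverse the direction
of the Liouville field; compare \cite{LM}. The estimate persists for nearby $t$
and is convex in the exact form. We may therefore arrange it uniformly in $t$.

Define a smooth vector field $Y_t$ on $\overline X$ by
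$\omega_t(Y_t,\cdot)=-\dot\beta_t$. For $\delta>0$ we have
$\dd\phi(Y_t-\delta Z_t)<0$ near $D$. So the flow $\psi_t$ of $Y_t-\delta Z_t$ is
defined on $X$ for $0\le t\le1$. Cartan's formula gives
$\psi_t^*\theta_t=e^{-\delta t}\theta_0$ modulo exact forms. Thus each Liouville
domain for $\theta_0$, scaled by $e^{-\delta}$, embeds exactly in $(X,\theta_1)$.
The embedding is compatible with the identification of symplectic cohomologies
along the path. Reversing the path gives the converse. Apply (S1) and let
$\delta\to0$.
\end{proof}

Call a potential \emph{algebraic} if it equals $\max_jr_j\log|g_j|+O(1)$ for finitely
many regular functions $g_j$ and positive rationals $r_j$. Its \emph{slope} is
$w=\max_jr_jh_{g_j}$. Note that $\phi\le w(u)+O(1)$ on $T$.

\begin{proposition}\label{prop:count}
Let $\phi$ be an algebraic potential with slope $w$. Then $c_\phi$ is finite, and for
$a\ge0$ and $\nu\in\Z^m$,
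\[
 \dim\{s\in S_\nu:c_\phi(s)\le a\}=\#\{p\in N:\deg p=\nu,\ w(p)\le a\}.
\]
If $\Pi$ is a convex body interior to $M_+$, the same holds for a potential of the
form $\max(\phi,h_\Pi(u))+O(1)$, with $w$ replaced by $\max(w,h_\Pi)$.
\end{proposition}
\begin{proof}
For multiples of standard potentials this follows from Lemma~\ref{lem:standard}.
For algebraic $\phi$, scale to make the $r_j$ integers. Choose $\overline X$ on
which $1$ and the $g_j^{r_j}$ define a morphism. Their polar divisor $H$ is
semiample, has support $D$, and has weight function $w$. Adding a small ample
divisor supported on $D$ makes it ample. So, up to constants, $\phi$ lies between
two multiples of standard potentials whose weight functions are within a factor
$1\pm\delta$ of $w$. Lemma~\ref{lem:monotone} gives the formula when $a$ is not a
value of $w$ on $N$. Both sides are right continuous in $a$, so it holds always.
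For the last assertion, approximate $\Pi$ from inside and outside by rational
polytopes in $M_+$, and argue in the same way.
\end{proof}

\section{Symplectic cohomology of principal cluster varieties}

\subsection{Toric segments}

Fix a smooth convex function $\chi:\R\to\R$ which vanishes on $(-\infty,2]$ and has
slope one on $[3,\infty)$. Fix also a Euclidean norm on $N_\R$. If $\Psi$ is a convex
function of $v\in N_\R$, then
\[
 \dd^c\Psi+\epsilon\langle Kv,\dd\vartheta\rangle=\langle\mu(v),\dd\vartheta\rangle,
 \qquad \mu=\nabla\Psi+\epsilon K.
\]
The next lemma locates the preimage of a segment under $\mu$, uniformly in $\epsilon$.

\begin{lemma}\label{lem:segment}
Let $\psi$ be convex on $N_\R$ and smooth away from $0$, with $\psi(0)\le1$. Put
$\Psi=\chi\circ\psi$ and let $\epsilon>0$. Then $\mu$ is an open embedding and
$\mu(0)=0$. If $\xi\in M_\R$ and the set
\[
 Q_\xi=\{v:\psi(v)-\langle\xi,v\rangle\le3\}
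\]
is compact, then $\mu(Q_\xi)$ contains the segment $[0,\xi]$.
\end{lemma}
\begin{proof}
Suppose $\mu(v)=\mu(v')$. As $K$ is skew,
$\langle\nabla\Psi(v)-\nabla\Psi(v'),v-v'\rangle=0$. Convexity gives
$\nabla\Psi(v)=\nabla\Psi(v')$, so $K(v-v')=0$ and $v=v'$. The same argument shows
that the derivative of $\mu$ is invertible.

It remains to show that a solution of $\mu(v)=t\xi$ with $0<t\le1$ lies in $Q_\xi$.
Then the set of $t$ for which there is a solution is open and closed. Pairing with
$v$ gives
\[
 \chi'(\psi(v))\,\langle\nabla\psi(v),v\rangle=t\langle\xi,v\rangle.
\]
If $\chi'(\psi(v))=0$, then $\psi(v)\le3$ and $\langle\xi,v\rangle=0$. Otherwise
$\psi(v)>2$ and $\langle\nabla\psi(v),v\rangle\ge\psi(v)-1>0$, so
$\langle\xi,v\rangle>0$. This suffices if $\psi(v)\le3$. If $\psi(v)>3$, then
$\chi'(\psi(v))=1$ and $\psi(v)-1\le\langle\xi,v\rangle$.
\end{proof}

\subsection{Newton polytopes}

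\begin{proposition}\label{prop:newton}
Let $\phi$ be a potential, and let $0\ne g\in\cO(X)$ with $\log|g|-\phi$ bounded above.
Then $h_{\rho(s)}(\lead g)\le c_\phi(s)$ whenever $\rho(s)\ne0$.
\end{proposition}
\begin{proof}
We embed a cotangent neighborhood which reaches almost to $q=\lead g$.

Choose affinely independent $\ell_0,\dots,\ell_n\in M_+\cap M$. There is $C_1>0$
with $\log|z^{\ell_j}|\le C_1\phi+O(1)$. Fix a large integer $k$, put
$q_j=q+\ell_j/k$, and let $\xi$ be the barycenter of the $q_j$. Choose $0<\delta<1$
so that their convex hull contains the ball of radius $2\delta$ about $\xi$. Put
\[
 h(v)=\max_j\langle q_j,v\rangle,\qquad
 \psi(v)=\langle\xi,v\rangle+\delta\sqrt{1+|v|^2}.
\]
Choose $C_2$ so that $h+n-C_2<\psi-1$ on $|v|\le4/\delta$. Since $h-\psi\to\infty$,
there is $r_1$ with $h-n-C_2>\psi+1$ near $|v|=r_1$.

Let $u_0$ be a large multiple of $u_*$, and put $v=u-u_0$. On $|v|\le r_1$, the ratio
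$g/z^q$ is then uniformly close to a nonzero constant. For suitable constants $c_j$,
the psh function
\[
 \phi_1=\frac1{2k}\log\sum_j|c_jg^kz^{\ell_j}|^2
\]
therefore differs from $h$ by at most $n$ there. Let $\phi_2$ be
$\rmax(\psi,\phi_1-C_2)$ on $|v|\le r_1$, and $\phi_1-C_2$ elsewhere on $X$. For large
$C_3$, the potential
\[
 \phi_3=\rmax\bigl(\chi\circ\phi_2,\ (1+2C_1/k)\phi-C_3\bigr)
\]
equals $\Psi=\chi\circ\psi$ on $|v|\le4/\delta$, and equals its second argument near
infinity.

The vector $\ell=-Ku_0$ is interior to $M_+$. So
$\psi_\ell=\rmax(\langle\ell,u\rangle,-C_4)$ extends to a smooth psh function on $X$.
For large $C_4$ it equals $\langle\ell,u\rangle$ on any given compact subset of $T$.
On a large sublevel set $V$ of $\phi_3$, consider
\[
 \theta_\epsilon=\dd^c\phi_3+\epsilon(\lambda+\dd^c\psi_\ell).
\]
On $|v|\le4/\delta$ this is $\langle\nabla\Psi+\epsilon Kv,\dd\vartheta\rangle$, and
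$Q_\xi\subset\{|v|\le3/\delta\}$. By Lemma~\ref{lem:segment}, $V$ contains $W_\Pi$
for a thin convex neighborhood $\Pi$ of $[0,\xi]$, with zero section $\{u=u_0\}$.

Restriction to this torus is again $\rho$. Indeed, $\{u=tu_0\}$ is exact for
$\epsilon(\lambda+t\,\dd^c\psi_\ell)$ for $0\le t\le1$, and the admissible forms for
which $\{u=u_0\}$ is exact form a convex set. So (S1) gives
$h_{\rho(s)}(\xi)\le c(s;V,\theta_\epsilon)$. Letting $\epsilon\to0$, we obtain
$h_{\rho(s)}(\xi)\le(1+2C_1/k)c_\phi(s)$. Now let $k\to\infty$.
\end{proof}

\subsection{Spikes}

\begin{proposition}\label{prop:spike}
Let $\phi$ be an algebraic potential with slope $w$. Let $p\in N$ have
$\nu=\deg p\ne0$, and let $a>w(p)$. There is $s\in S_\nu$ with $c_\phi(s)<a$ such
that $z^p$ occurs in $\rho(s)$.
\end{proposition}
\begin{proof}
We first construct the spike and a family of shavings of it.

Since $\deg p\ne0$, pairing with $p$ maps the interior of $M_+$ onto $\R$. Choose a
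ball $\Pi_0$ in this interior, with center $\xi_*$ and radius $\delta<1$, such that
$h_0=h_{\Pi_0}$ satisfies $w(p)<h_0(p)<a$. Choose a closed cone $\cC'$, with $p$ in
its interior, on which $h_0>w$ away from the origin. Put $\xi_0=\nabla h_0(p)$. There
is $c>0$ such that
\begin{equation}\label{eq:cone}
 h_0(v)-\langle\xi_0,v\rangle\ge2c|v|\qquad\text{for }v\notin\cC'.
\end{equation}

Let $\cC\subset\cC'$ be a thin closed round cone about $p$. Let $b\ge0$ be smooth away
from $0$, homogeneous of degree one and supported in $\cC$, with $b(p)>0$. We take
$\cC$ thin enough, and then $b$ small enough in $C^2$ on the unit sphere, that the
following hold for $0\le t\le1$.
\begin{enumerate}[label=(\roman*)]
\item $h_t=h_0-tb$ is the support function of a body $\Pi_t$ with positively curved
boundary and $\xi_*$ in its interior, and $h_t\ge w$ on $\cC'$.
\item $|\nabla h_t-\xi_0|<c/2$ on $\cC$.
\item The only lattice point $p'$ in a slightly larger cone than $\cC$ with $h_t(p')$
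near the interval $[h_1(p),h_0(p)]$ is $p$.
\end{enumerate}
With $v=u$, put
\[
 \psi_t(v)=\langle\xi_*,v\rangle+\sqrt{\delta^2+(\delta|v|-tb(v))^2},\qquad
 \Psi_t=\chi\circ\psi_t,\qquad \phi_t=\rmax(\phi-C,\Psi_t).
\]
The function $\psi_t$ is strictly convex and equals $h_t+O(1)$. It tends to $-\infty$
at $X\setminus T$, because $\Pi_t$ is interior to $M_+$. Hence $\phi_t$ is a potential.
It is independent of $t$ away from $\{v\in\cC\}$. Since $\phi\le w(u)+O(1)$, we can fix
$C$ so large that
\begin{equation}\label{eq:toric}
 \phi_t=\Psi_t\quad\text{near }\ \cC'\cup\{|v|\le3/c\}.
\end{equation}

Next we find a class which notices the shaving. Put $a_1=h_1(p)$. We have
$\max(w,h_1)\le\max(w,h_0)$, and at $p$ these take the values $a_1<h_0(p)$. By
Proposition~\ref{prop:count}, there is $s\in S_\nu$ with
\[
 c_{\phi_1}(s)\le a_1<c_{\phi_0}(s).
\]
Lemma~\ref{lem:monotone} gives $c_\phi(s)\le a_1<a$.

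Fix a large regular value $R$ of $\phi_0$, and then a small $\epsilon>0$. The sets
$V_t=\{\phi_t\le R\}$ are Liouville domains for $\theta_t=\dd^c\phi_t+\epsilon\lambda$.
The function $c(t)=c(s;V_t,\theta_t)$ is continuous by (S3). For a sufficiently small
$\zeta>0$ our choices give $c(1)<a_1+\zeta$ and $c(0)>a_1+2\zeta$. By (S2), there is
$a_*\in(a_1+\zeta,a_1+2\zeta)$ with a neighborhood containing no period of
$\partial V_0$. Choose $t$ with $c(t)=a_*$.

The part of $\partial V_t$ over $\cC$ is a union of tori invariant under the Reeb flow.
The remaining part is independent of $t$. So every orbit of period near $a_*$ lies over
$\cC$. Put $\mu=\nabla\Psi_t+\epsilon K$. As $R\to\infty$, and then $\epsilon\to0$, the
hypersurface $\mu(\cC\cap\{\Psi_t=R\})$ converges smoothly to
$\nabla h_t(\cC)\subset\partial\Pi_t$, uniformly in $t$. It is therefore strictly convex.
Its orbits lie over the points with an integral conormal $p'$, and have period close to
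$h_t(p')$. By (iii), the orbits of period near $a_*$ form a single torus $\Theta$, of
class $p$.

It remains to join $\Theta$ to $L$. Let $\xi$ be the value of $\mu$ on $\Theta$. For small
$\epsilon$ it is interior to $\Pi_t$, so the set $Q_\xi$ for $\psi_t$ is compact. By (ii),
$|\xi-\xi_0|<c$. Then \eqref{eq:cone} gives $Q_\xi\subset\cC'\cup\{|v|\le3/c\}$. By
Lemma~\ref{lem:segment} and \eqref{eq:toric}, the preimage of $[0,\xi]$ lies in the region
where $\theta_t=\langle\mu,\dd\vartheta\rangle$. Apart from its ends, this preimage is swept
out by the backward Liouville flow of $\Theta$, so it lies in the interior of $V_t$. Thus
$V_t$ contains $W_\Pi$, for a thin convex body $\Pi$ about $[0,\xi]$ whose boundary agrees
with that of $V_t$ near $\Theta$. Its zero section is $L$. Lemma~\ref{lem:touch} completes
the proof.
\end{proof}

Combining the two propositions gives the statement which we will apply on both sides.

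\begin{proposition}\label{prop:pointed}
Let $G$ be a finite set of nonzero regular functions on $X$, containing $1$. Let $p\in N$
have $\nu=\deg p\ne0$, and let $a$ be a positive integer with $h_g(p)\le a$ for all
$g\in G$. There is $s\in S_\nu$ such that
\[
 \lead\rho(s)=p,\qquad h_{\rho(s)}(\lead g)\le a\quad(g\in G).
\]
Moreover $c_\phi(s)<a+1$ for every potential $\phi\le\max_G\log|g|+O(1)$.
\end{proposition}
\begin{proof}
Fix an integer $k$ larger than the absolute values of the entries of $\nu$. For each $j$,
multiply $x_j^k$ by a monomial in the $y_i$ to get $z^{\ell_j}$ with
$a-k<\langle\ell_j,p\rangle\le a$. Add these monomials to $G$. For small rational
$\zeta>0$, the algebraic potential
\[
 \phi_G=\tfrac12\log\sum_{g\in G}|g|^2+\zeta\log(1+\phi_\infty)
\]
has slope less than $a+1$ at $p$. Proposition~\ref{prop:spike} gives $s\in S_\nu$ with
$c_{\phi_G}(s)<a+1$ and $p\in\supp\rho(s)$. Proposition~\ref{prop:newton} and integrality
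give $h_{\rho(s)}(\lead g)\le a$ for all $g\in G$. The last assertion follows from
Lemma~\ref{lem:monotone}.

Let $p'\in\supp\rho(s)$. It has degree $\nu$, so $p'-p=\sum n_je_j$. Then
$kn_j=\langle\ell_j,p'-p\rangle<k$, and $n_j\le0$. Hence $\lead\rho(s)=p$.
\end{proof}

\begin{remark}
This proposition does not use \eqref{eq:rankone}, and it checks the sign convention
there. Take $X=\cN$, $\deg p<0$, and let $G$ contain $y^{-k}(1+y)/x$ with $k$ large. With
$a$ the value of its support function at $p$, we find that $\rho(s)$ is a multiple of
$z^p$. These are indeed monomials which are regular on $X^\vee$.
\end{remark}

\subsection{Spikes and mirrors}

\begin{proof}[Proof of Theorem~\ref{thm:SH}]
If $B=0$, then $X=\cN^m$ and the result is contained in \cite{HS2}. Assume $B\ne0$. By
Lemma~\ref{lem:wall}, $\rho$ is a graded homomorphism $S\to A$. Fix $\nu\ne0$.

We show that $S_\nu\to A_\nu$ is injective. Take $G\ni1$ generating $\cO(X)$, and put
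$\phi=\frac12\log\sum_G|g|^2$. Its slope $w$ is integral on $N$. For a positive integer $a$,
Proposition~\ref{prop:count} shows that $\{s\in S_\nu:c_\phi(s)<a+1\}$ has dimension equal
to the number of $p$ of degree $\nu$ with $w(p)\le a$. By Proposition~\ref{prop:pointed},
each such $p$ is a leading exponent in the image. So $\rho$ is injective on this space.
These spaces exhaust $S_\nu$.

We show that $S_\nu\to A_\nu$ is surjective. Choose a finite set $Q\subset M$ with $0$
interior to its convex hull, whose elements have nonzero degree in the sense of $X^\vee$.
For a positive integer $a$, let
\[
 E_a=\{\varphi\in A_\nu:h_\varphi(q)\le a\text{ for all }q\in Q\}\cup\{0\}.
\]
These finite dimensional spaces exhaust $A_\nu$. Choose a basis of $E_a$ with distinct
leading exponents, and let $P\subset N$ be the set of these exponents.

Apply Proposition~\ref{prop:pointed} and Lemma~\ref{lem:wall} to $X^\vee$, with the set
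consisting of this basis and $1$, and with the lattice point $q\in Q$. We obtain
$g_q\in\cO(X)$ such that
\[
 \lead g_q=q,\qquad h_{g_q}(p)\le a\quad(p\in P).
\]
Now apply the proposition to $X$, with the set consisting of the $g_q$ and $1$, and with the
lattice point $p\in P$. We obtain $s_p\in S_\nu$ such that
\[
 \lead\rho(s_p)=p,\qquad h_{\rho(s_p)}(q)\le a\quad(q\in Q).
\]
The $\rho(s_p)$ lie in $E_a$, are independent, and number $\dim E_a$. So
$E_a\subset\rho(S)$.

Finally we treat degree zero. Since $B\ne0$, some frozen coordinate $b_i\in A$ has nonzero
degree. Let $s,s'\in S$ be the homogeneous lifts of $b_i,b_i^{-1}$. For $\varphi\in A_0$, the
element $\varphi b_i$ is in the image, and hence so is $\varphi$. If $s''\in S_0$ is in the
kernel, then $s''s=0$ by injectivity in nonzero degree. So $s''e=s''$, where $e=1-ss'$. As $e$
is itself in the kernel, $e^2=e$. By \eqref{eq:idempotent} we have $e=0$, and so $s''=0$.
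\end{proof}

\section{Mirror symmetry for smooth cluster varieties}

\subsection{Principal coefficients}

\begin{proposition}\label{prop:principal}
If $X$ and $X^\vee$ are smooth of finite type, there is an equivalence
$\Fuk(X)\simeq\Perf(A)$ which induces $\rho$ on $\HH^0$.
\end{proposition}
\begin{proof}
We apply Theorem~\ref{thm:recognition} to the endomorphism algebra of a generator.
Hypothesis (H1) follows from Theorem~\ref{thm:SH}, the facts recalled before
Lemma~\ref{lem:standard}, and the volume form of $X^\vee$. For (H2), take $O_k=U_k^\vee$
and the functors of Lemma~\ref{lem:wall}.

It remains to arrange nonzero rank. The rank of $q_k(E)$ is, up to sign, the Euler
characteristic of $\RHom(E,L)$. For a cocore $E$ this is its intersection number with $L$.
Since $\int_L\eta\ne0$, the class of $L$ is nonzero in rational homology, so some cocore has
nonzero rank. Take the generator to be the sum of all cocores and sufficiently many more
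copies of that one.
\end{proof}

The torus $\mathbb T=\Hom(\Z^m,\C^*)$ acts on $\Fuk(X)$ by twisting with local systems
pulled back along $(y_1,\dots,y_m)$. The equivalence can be made equivariant, where
$\mathbb T$ acts on $A$ through the grading; compare \cite[Lemma~C.1]{HS1}. Indeed, the
translates of $\cO$ form a line bundle on $\mathbb T\times X^\vee$. It is trivial on
$1\times X^\vee$, hence trivial. A trivialization normalized at $1$ gives a cocycle, which is
a unit on $\mathbb T\times\mathbb T\times X^\vee$ equal to $1$ when either torus coordinate
is. By Rosenlicht's lemma this unit is $1$. So $\cO$ is equivariant, and
\cite[Lemma~6.1]{HS2} applies. The action on $A=\HH^0$ is the grading because $\rho$ is graded.

\subsection{Coefficients}

We adapt the covering argument of \cite{HS1,HS2} to the affine Weinstein structure.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $Y=\cU(\widetilde B)$, $P=X\times(\C^*)^f$ and $P^\vee=X^\vee\times(\C^*)^f$. The frozen
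coordinates define a map $P\to(\C^*)^{m+f}$. By \cite[Lemma~6.8 and proof of Lemma~6.9]{HS2},
its pullback along a suitable isogeny is $Y\times(\C^*)^m$. The corresponding finite index
subgroup of $\Gamma=\Z^{m+f}$ is $\Gamma_Y\oplus\Gamma'$. Here
$\Gamma_Y=\{(C^\T c,c):c\in\Z^f\}$ comes from the frozen coordinates of $Y$, and
$\Gamma'\cong\Z^m$ comes from the second factor. This finite \'etale cover shows that $X$ is
smooth of finite type. So is $X^\vee$, since $P^\vee$ is a torus torsor over the mirror stack.

Let $\cE_P$ and $\cE_Y$ be the endomorphism algebras of the cocores of $P$ and $Y$. Winding
numbers grade $\cE_P$ by $\Gamma$. By the equivariant form of Proposition~\ref{prop:principal}
and the K\"unneth formula \cite{GPS}, $\cE_P$ is graded Morita equivalent to $\cO(P^\vee)$.

The affine Weinstein structure on $P$ lifts to that of the finite cover. The cocores upstairs
are the lifts of those downstairs. Morphisms between lifts are the summands of $\cE_P$ indexed
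by cosets of $\Gamma_Y\oplus\Gamma'$. Using K\"unneth on the cover, we obtain
\[
 \{\Gamma/\Gamma_Y\text{-graded }\cE_P\text{-modules}\}
 \simeq\{\Gamma'\text{-graded }\cE_Y\otimes\C[\Gamma']\text{-modules}\}
 \simeq\Mod_{\cE_Y}.
\]
Identify $\Gamma/\Gamma_Y$ with $\Z^m$ by $(a,c)\mapsto C^\T c-a$. By
Section~\ref{sec:coordinates}, the seed coordinates of $P^\vee$ then have weights
$[\,I_m\mid B^\T\mid C^\T\,]$. So the category on the left is
$\operatorname{QCoh}(\cX(\widetilde B^\vee))$. Pass to compact objects.
\end{proof}

\section{The positive locus}

\subsection{Chords}

The following is a variant of the criteria for homological sections in \cite{Pas,Pom}.
Let $\tau$ be complex conjugation on $X$.

\begin{lemma}\label{lem:chords}
Suppose some $g\in\cO(X)$ has positive coefficients and has $0$ interior to $\Newt(g)$. Then
$L_+$ is closed in $X$. For the Liouville form of a real affine embedding, $\HW^*(L_+,L_+)$ is
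concentrated in degree zero.
\end{lemma}
\begin{proof}
We construct a compactification which is toric near the closure of $L_+$, make the Liouville
form toric there, and list the chords.

Take $\iota$ to be real. Let $\overline T$ be a smooth projective toric variety whose fan refines
the normal fan of $\Newt(g)$. Choose an ample lattice polytope $\Pi_1\subset M_+$ for it. For
large $k$, the polytope $k\Newt(g)+\Pi_1$ contains $0$ and each $\Newt(\iota_j)$ in its interior.
Embed $X$ in projective space by
\[
 1,\qquad\iota_j,\qquad g^kz^q\quad(q\in\Pi_1\cap M).
\]
Let $O\subset\overline T$ be the locus where $g$, as a section of the line bundle of $\Newt(g)$,
does not vanish. By positivity, $O$ contains the compact nonnegative part $\Delta_+$ of
$\overline T$. The sections $g^kz^q$ embed $O$, so $O$ is an open subset of the closure of $X$.
The section $1$ vanishes exactly on the toric boundary, so $O\cap X=O\cap T$. In particular
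$L_+=\Delta_+\cap X$ is closed.

Resolve over $\R$, without changing $X\cup O$. We get $\overline X$ and an ample divisor
$\sum\kappa_iD_i$ which on $O$ agrees with an ample toric divisor of $\overline T$. Let $\phi$ be
a $\tau$-invariant standard potential, and let $\psi(u)$ be a standard toric potential for this
divisor on $\overline T$. Then $\psi-\phi$ is smooth on $O$.

The form $\beta=\dd^c(\psi-\phi)$ is $\tau$-anti-invariant, so it pulls back to zero on $O(\R)$.
Choose an anti-invariant function $F$ such that $\beta-\dd F$ vanishes at the points of $O(\R)$.
Take invariant cutoffs $\varrho_1,\varrho_2$. The first has compact support in $O$ and is one near
$\Delta_+$. The second is a function of the distance $r$ to $O(\R)$, is one near $r=0$, and has
small support, with $r|\dd\varrho_2|$ small. Put
\[
 \theta=\dd^c\phi+\varrho_1\varrho_2(\beta-\dd F)+\dd(\varrho_1F).
\]
Then $\dd\theta$ is uniformly close to a pointwise convex combination of two K\"ahler forms, so it
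tames $I$ on $\overline X$. Near $\Delta_+$ we have $\theta=\langle\mu,\dd\vartheta\rangle$, with
$\mu=\nabla\psi$. Let $l_i(\mu)\ge0$ be the affine functions defining the moment polytope. Add to
$\phi$ a smooth invariant function on $\overline X$ to obtain $\phi'$, which near $\Delta_+$ equals
the strictly convex function $-\frac12\sum\kappa_i\log l_i(\mu)$.

In a metric on $\overline X$, the form $\theta-\dd^c\phi'$ is bounded. By taming, the Liouville field
satisfies $\dd\phi'(Z)\ge c|\dd\phi'|^2$ near $D$. Also $|\dd\phi'|\ge e^{\delta\phi'}$ near $D$ for some
$\delta>0$. This has three consequences. First, $V_R=\{\phi'\le R\}$ is a Liouville domain for large
$R$, and the same estimate along the linear path deforms it $\tau$-equivariantly to the standard one.
This deformation preserves $L_+$, which is a component of the fixed locus. Second, the Liouville flow
crosses all the $\partial V_R$ in bounded time. So a given class in $\HW^*(L_+,L_+)$ comes from one
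slope $a$ on all $V_R$. Third, the Reeb field of $\partial V_R$ has length $O(|\dd\phi'|^{-1})$, which
tends to zero.

For large $R$, the chords of $L_+$ of period at most $a$ therefore remain in the toric neighborhood of
$\Delta_+$. There they are chords of a cotangent fiber in a strictly convex domain of $T^*L$, with the
standard grading. Each is nondegenerate of degree zero. Since $L_+\cap V_R$ is contractible, the Floer
cohomology of slope $a$ lies in degree zero.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:cluster} and Corollary~\ref{cor:FG}}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
The cluster variables at the end of a reddening sequence have positive Laurent expansions, and their
$g$-vectors are the negatives of the standard basis vectors \cite{GHKK}. Their sum with the $x_i$ and
$y_i^{\pm1}$ satisfies the hypothesis of Lemma~\ref{lem:chords}.

We can now apply \cite[Lemma~5.9]{HS2}. The embedding it requires is \cite[Lemma~5.8]{HS2}. Properness
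of $L_+$ is Lemma~\ref{lem:chords}. The primitive is that of Lemma~\ref{lem:primitive}; exactness
passes to the other seed tori by \cite[Lemma~4.13]{HS1}. We obtain a cluster-admissible form
$\lambda_\pr$. By its construction, it is the pullback of a real affine K\"ahler Liouville form under
a diffeomorphism which preserves $L_+$ and the grading.

By Proposition~\ref{prop:principal}, $\Fuk(X,\lambda_\pr)\simeq\Perf(A)$. By Lemma~\ref{lem:chords},
$L_+$ corresponds to a perfect complex $P$ with $\REnd(P)$ in degree zero. If a minimal model of $P$ at a
point occupies degrees from $i$ to $j$, then $H^{j-i}\REnd(P)\ne0$ by Nakayama's lemma. So $P$ is a
shifted vector bundle. Viterbo restriction takes $L_+$ to a cotangent fiber, and so gives a unital map
from $\operatorname{End}(P)$ to the commutative ring $\C[N]$. Hence $P$ has rank one. Thus $L_+$
generates, and $A'=\operatorname{End}(L_+)=\SH^0(X,\lambda_\pr)$ is abstractly isomorphic to $A$.

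Let $\rho':A'\to\C[N]$ be restriction to $L$. Its image lies in $A$, by the proof of
Lemma~\ref{lem:wall} and \cite[Lemma~5.11]{HS2}. A large Liouville domain for $\lambda_\pr$ is, after
scaling, a subdomain for an admissible form. So $\rho$ factors through $\rho'$, and $\rho'$ maps onto
$A$ by Theorem~\ref{thm:SH}. A surjection between isomorphic Noetherian rings is an isomorphism. We
obtain an equivalence $\Perf(A)\simeq\Fuk(X,\lambda_\pr)$ which takes $\cO$ to $L_+$ and is compatible
with the initial seed.

Compatibility with one seed implies compatibility with all \cite[Lemma~6.17]{HS2}. Cluster mirror
symmetry for $\lambda_\pr$ implies equivariant cluster mirror symmetry for every full rank
$\widetilde B$ \cite[Theorem~6.15]{HS2}. The comparison with the K\"ahler form is
\cite[Proposition~6.13]{HS2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FG}]
The Fock--Goncharov seeds for $G$ and $G^\vee$ are Langlands dual, and have reddening sequences
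\cite{GS19}. They have full rank, because the ensemble map is an isogeny on seed tori. The upper cluster
variety is the smooth affine variety $\mathcal A^\times_{G,\Sigma}$ \cite[Sections~3--4]{IOS}. Applying
this also to the simply connected cover of $G^\vee$, and using the finite covers in the proof of
Theorem~\ref{thm:main}, we see that both principal varieties are smooth of finite type. So
Theorem~\ref{thm:cluster} applies.

The mirror stack is a quotient $[V/\Lambda]$ of a smooth affine variety by a finite group
\cite[Proposition~6.11]{HS2}. Its coarse space is the affinization of the cluster $\cX$ variety, which is
the smooth variety $\mathcal P_{G^\vee,\Sigma}$ \cite[Theorem~1.1]{Shen}. The group acts freely over the
cluster tori, hence outside codimension two. By purity of the branch locus it acts freely everywhere.
Thus $\cX(\widetilde B^\vee)=\mathcal P_{G^\vee,\Sigma}$.
\end{proof}

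\end{document}
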